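\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\CC}{\mathcal C}
\newcommand{\BB}{\mathcal B}
\newcommand{\GG}{\mathcal G}
\newcommand{\KK}{\mathcal K}
\newcommand{\sm}{\setminus}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Core Entropy of Complex H\'enon Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We define core entropy for complex H\'enon maps with connected Julia set as the entropy carried by the points at which two external rays land together. For Jacobian zero this gives back Thurston's entropy of the Hubbard tree of a postcritically finite polynomial, as well as the core entropy of Dudko and Schleicher on the whole Mandelbrot set.

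We prove that in every degree $d$ core entropy is continuous on the connectedness locus of H\'enon maps with Jacobian of modulus less than $d^{-2}$, including Jacobian zero. We assume neither hyperbolicity nor local connectivity. Moreover, core entropy is approximated by horseshoes of biaccessible points that persist under perturbation.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

Topological entropy is the exponential growth rate of the number of orbit segments that can be told apart. For real polynomials it is an interesting function of the parameter, as Milnor and Thurston showed \cite{MT}, whereas every complex polynomial of degree $d$ has entropy $\log d$. Thurston found the appropriate complex invariant: the \emph{core entropy} of a postcritically finite polynomial is the entropy on its Hubbard tree \cite{Th}. Equivalently, it is the entropy carried by the \emph{biaccessible} points, those at which two external rays land.

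Thurston asked whether core entropy is continuous. For quadratic polynomials this was proved by Dudko and Schleicher \cite{DS} and by Tiozzo \cite{Ti}. Gao and Tiozzo \cite{GT} treated critical portraits and postcritically finite polynomials of any degree, and very recently Gao \cite{Gao} obtained a continuous extension to all polynomials. Each of these proofs rests on the combinatorics of finitely many critical orbits.

We take up the question in two complex variables, for H\'enon maps
\[
f(z,w)=(p(z)-bw,\,z),
\]
where $p$ is monic of degree $d\ge2$ and $b\in\C$ is the Jacobian. Again the topological entropy always equals $\log d$. Bedford and Smillie \cite{BS6,BS7} constructed external rays when the Julia set is connected, so biaccessibility makes sense. However, for $b\ne0$ there are no critical points. Their role is played by tangencies, of which there may be infinitely many, with no a priori bound on their orders. Hubbard trees have been constructed for certain hyperbolic maps \cite{Is}, but no combinatorial model is available in general.

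Let $\CC=\CC_d$ be the set of pairs $(p,b)$ such that either $0<|b|<d^{-2}$ and the Julia set of $f$ is connected, or $b=0$ and the Julia set of $p$ is connected. For $f\in\CC$ we consider invariant measures on the set of pairs of external rays that land together, and let $h(f)$ be the supremum of the entropies of their landing points (Definition~\ref{Def:Entropy}). For $b=0$ this is Thurston's core entropy if $p$ is postcritically finite, and it is the function of \cite{DS} if $d=2$ (Lemma~\ref{Lem:Agree}).

\begin{theorem}[Continuity of Core Entropy in Dimension Two]\label{Thm:Main}
For every $d\ge2$, the function $h\colon\CC_d\to[0,\log d]$ is continuous.
\end{theorem}

In particular, if H\'enon maps with connected Julia sets converge to any polynomial $z^2+c$ in the Mandelbrot set, then their core entropies converge to that of $c$. If $p$ is hyperbolic with connected Julia set, then $(p,b)\in\CC$ for all small $b$ \cite{HO2}. Hence for $d=2$ the values of $h$ at maps with $b\ne0$ are dense in $[0,\log2]$.

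Our second result shows where the entropy is located.

\begin{theorem}[Biaccessible Horseshoes]\label{Thm:Horseshoe}
Let $f\in\CC$ and $0<h_0<h(f)$. Then every $g\in\CC$ close to $f$ has a horseshoe of entropy at least $h_0$, each point of which is the landing point of two external rays.
\end{theorem}

Our theorems do not cover disconnected Julia sets, which \cite{Gao} does in one variable. The bound $|b|<d^{-2}$ is the usual condition of moderate dissipation. It is used only in Proposition~\ref{Prop:Plaques}, and we do not know whether it can be removed.

The definitions are given in Section~\ref{Sec:Def}. In Section~\ref{Sec:Escaping} we study the escaping set close to its boundary; this takes the place of the combinatorics of critical orbits. In Section~\ref{Sec:Horseshoes} we attach rays to Katok's horseshoes, which proves Theorem~\ref{Thm:Horseshoe} and lower semicontinuity. In one variable, horseshoes serve the same purpose in \cite{Gao}. The main difficulty is upper semicontinuity, proved in Section~\ref{Sec:Continuity}.

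Several ideas are borrowed. Normalizing unstable disks by the Green function is due to Bedford and Smillie \cite{BS8}. The principle that entropy is carried by times of bounded geometry comes from Buzzi, Crovisier and Sarig \cite{BCS} and from Burguet \cite{Bu}. The use of Wiman's theorem on stable manifolds goes back to Dujardin and Lyubich \cite{DL} and Lyubich and Peters \cite{LP}, and for invariant measures to Crovisier and Pujals \cite{CP}.

\section{Definitions}\label{Sec:Def}

We recall some standard facts \cite{FS,HO1}. All constants are uniform for maps in a small compact neighborhood of a given $f$, also when $b=0$, unless we say otherwise.

The Green function $G=\lim d^{-n}\log^+\|f^n\|$ is plurisubharmonic and satisfies $G\circ f=d\cdot G$. It vanishes exactly on the set $K^+$ of points with bounded forward orbits, and it is pluriharmonic on $U^+=\C^2\sm K^+$. A point has \emph{depth} $k$ if $G=d^{-k}$ there. Let $K^-$ be the set of points that have a bounded backward orbit. The set $X=K^-\cap\{G\le1\}$ is compact. For $b\ne0$ the Julia set is $\partial K^+\cap\partial K^-$.

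Choose $R$ large, so that in particular the $2$-neighborhood of $X$ lies in the bidisk of radius $R/3$. The sets
\[
W=\{|w|\le\max(|z|,R)\}\supset K^-,\qquad V^+=\{|z|\ge\max(|w|,R)\}
\]
are forward invariant. On $W$, the function $G$ is proper and jointly continuous in the point and the map. On $V^+$ there is the B\"ottcher function $\varphi\sim z$, with $\log|\varphi|=G$ and $\varphi\circ f=\varphi^d$. Fix a large $G_0\ge1$ such that $|z|>2R$ on $W\cap\{G\ge G_0\}$.

Let $\HH=\{\re s>0\}$. Distances and balls in $\HH$ refer to the hyperbolic metric $|ds|/\re s$. Locally on $U^+$ we have $G=\re s$ for a holomorphic function $s$ with values in $\HH$. It is unique up to an imaginary constant and can be continued along every path. Let $L\ge2$ be a Lipschitz constant for $f$ on a large ball. By iterating into $V^+$ we see that if $y\in W$ has depth $k\ge0$, then
\begin{equation}\label{Eq:Lip}
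s\colon B(y,cL^{-k})\to\HH\quad\text{is defined and $CL^k$-Lipschitz.}
\end{equation}

For $b\ne0$, the Green function $G^-$ of $f^{-1}$ vanishes exactly on $K^-$, is pluriharmonic elsewhere, and satisfies $G^-\circ f=G^-/d$. On the region $\{|w|\ge\max(|z|/2,R)\}$ it differs from $\log|w|-\frac{\log|b|}{d-1}$ by at most $\log2$. Let $\Gamma$ be $G^-$ divided by its infimum on this region. Then, uniformly as $b\to0$,
\begin{equation}\label{Eq:Gamma}
\Gamma\le C\text{ on }\{|z|,|w|\le R\},\qquad \{\Gamma<1,\ G\ge G_0\}\subset V^+\cap\{|w|<|z|/2\}.
\end{equation}
Near a map with $b\ne0$, the functions $\Gamma$ are uniformly H\"older on bounded sets, and $\max(G,\Gamma)$ is uniformly proper.

We use two structure theorems for $b\ne0$.
\begin{itemize}
\item (Hubbard and Oberste-Vorth \cite[\S8]{HO1}.) There is a holomorphic covering $I\colon\HH\times\C\to U^+$ with $G(I(s,\tau))=\re s$.
\item (Bedford and Smillie \cite{BS6}.) If $|b|<1$ and the Julia set is connected, then $K^-\cap U^+$ is a disjoint union of \emph{leaves}. Each leaf is the image of an injective holomorphic map $\psi\colon\HH\to\C^2$ with $G(\psi(s))=\re s$. For every saddle periodic point $q$, each component of $W^u(q)\cap U^+$ is a leaf.
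\end{itemize}
For $b=0$ we always consider points together with a backward orbit. Saddles are then repelling periodic points, unstable manifolds are parametrized by Poincar\'e functions, and the second statement follows from B\"ottcher's theorem.

\begin{definition}[Rays and Landing]
An \emph{external ray} of $f$ is a sequence $\psi=(\psi_n)_{n\in\Z}$ of holomorphic maps $\psi_n\colon\HH\to K^-$ with
\[
G(\psi_n(s))=\re s,\qquad f(\psi_n(s))=\psi_{n+1}(d\cdot s).
\]
It \emph{lands} at the orbit $x=(x_n)_{n\in\Z}$ if $\psi_n(s)\to x_n$ as $s\searrow0$ for every $n$, and if for some $s_0>0$ the diameter of $\psi_{-j}((0,s_0d^{-j}])$ tends to $0$ exponentially as $j\to\infty$.
\end{definition}

The ray in the usual sense is the curve $\psi_0((0,\infty))$. The last condition says that it reaches $x_0$ within the unstable manifold of $x_0$. The shift $n\mapsto n+1$ acts on rays and on orbits, and we denote it by $F$.

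\begin{definition}[Core Entropy]\label{Def:Entropy}
For $f\in\CC$, let $\BB_f$ be the set of triples $(\psi^1,\psi^2,x)$ where $\psi^1\ne\psi^2$ are rays that land at $x$. The \emph{core entropy} $h(f)$ is the supremum of the entropies $h_\mu(f)$, where $\mu$ is the distribution of $x_0$ under an $F$-invariant probability measure on $\BB_f$. If there is no such measure, we set $h(f)=0$.
\end{definition}

A \emph{state} is a tuple $\omega=(g,\psi^1,\psi^2,x)$ that consists of a map $g$ in our compact neighborhood, two arbitrary rays of $g$, and a bounded orbit of $g$. By Montel's theorem, states form a compact metrizable space, on which $F$ is a homeomorphism.

\begin{lemma}[The Case of Jacobian Zero]\label{Lem:Agree}
If $p$ is postcritically finite, then $h(p,0)$ is the entropy of $p$ on its Hubbard tree. For every $c$ in the Mandelbrot set, $h(z^2+c,0)$ is the core entropy defined in \cite{DS}.
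\end{lemma}
\begin{proof}
If $p$ is postcritically finite, all rays land in our sense, by expansion of the orbifold metric. Every biaccessible point eventually maps to the Hubbard tree, so the measures $\mu$ above live on the tree. Conversely, almost every point for an ergodic measure of positive entropy on the tree is the landing point of exactly two rays, so such a measure lifts to $\BB_f$. The first claim now follows from the variational principle.

For the second claim we use Theorem~\ref{Thm:Main}, whose proof does not depend on this lemma. Both functions are continuous and agree at Misiurewicz parameters, hence on the boundary of the Mandelbrot set. Both are constant on each interior component. For $h$ this holds because the B\"ottcher conjugacies within a component extend to bi-H\"older conjugacies of the closed basins of infinity.
\end{proof}

Finally, an \emph{$(n,\delta)$-ball} is the set of points whose orbits stay $\delta$-close to a given orbit up to time $n$.

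\section{The Escaping Set at Great Depth}\label{Sec:Escaping}

Connectedness of the Julia set enters through a Harnack inequality for $\Gamma$.

\begin{lemma}[Sliding of Paths]\label{Lem:Slide}
Let $f\in\CC$ with $b\ne0$, and let $\psi$ parametrize a leaf. Let $\alpha$ be a path in $U^+$ that starts at $\psi(s_1)$, and continue $s$ along $\alpha$ from the value $s_1$. Suppose that $s$ stays within distance $\ell$ of $s_0$.

Then $\alpha$ can be deformed to a path that starts at $\psi(s_0)$ and on which $s\equiv s_0$ and $\Gamma\le e^\ell\max_\alpha\Gamma$. During the deformation, points with $s=s_0$ are fixed and points of $K^-$ stay in their leaves.

Moreover, every holomorphic disk in $K^-\cap U^+$ lies in a leaf.
\end{lemma}
\begin{proof}
The leaves lift under $I$ to disjoint graphs over $\HH$, which form a holomorphic motion. By S{\l}odkowski's theorem \cite{Sl} it extends to a motion of all of $\C$. Thus $\HH\times\C$ is foliated by holomorphic graphs, each either contained in $I^{-1}(K^-)$ or disjoint from it. On each graph, $\Gamma\circ I$ is either zero or positive harmonic. Lift $\alpha$, move its points along these graphs, and apply Harnack's inequality.

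If a disk in $I^{-1}(K^-)$ does not lie in a graph, then by Hurwitz's theorem it meets an open set of graphs, so $K^-$ has interior. But $K^-$ has volume zero, because $f^{-1}(X)\subset X$ and $|b|<1$.
\end{proof}

\begin{lemma}[No Monodromy]\label{Lem:Monodromy}
Let $f\in\CC$, let $\psi$ parametrize a leaf, and let $B\subset\HH$ be the ball of radius $k/10$ around a point with real part $d^{-k}$. Let $s_1,s_2\in B$, and let $\alpha$ be a path in $U^+\cap\{|z|,|w|\le R\}$ from $\psi(s_1)$ to $\psi(s_2)$. Suppose that the continuation of $s$ from $s_1$ along $\alpha$ stays in $B$. If $k$ exceeds a uniform constant, then this continuation ends at $s_2$.
\end{lemma}
\begin{proof}
It ends at $s_2+iy$ for some real $y$ with $|y|\le Ce^{k/10}d^{-k}\le Cd^{-5k/6}$. If $b=0$, then $\varphi$ is defined on all of $U^+$, so $y\in2\pi\Z$ and hence $y=0$.

If $b\ne0$, put $n=\lceil3k/4\rceil$. Let $s_0$ have real part $G_0d^{-n}$ and the same imaginary part as the center of $B$. Sliding $\alpha$ to $s_0$ gives a path from $\psi(s_0)$ to $\psi(s_0-iy)$ on which $\Gamma\le Ce^{k/10}d^{k/4}<d^n$. By \eqref{Eq:Gamma} its image under $f^n$ lies in $V^+$, and $\varphi$ is constant on this image. Since $\varphi(f^n(\psi(s)))$ is a constant multiple of $e^{d^ns}$, we get $d^ny\in2\pi\Z$. Again $y=0$.
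\end{proof}

A \emph{plaque} of depth $k$ is the image under $I$ of a component of $\{\Gamma\circ I<1\}$ in a fiber $\{s\}\times\C$ with $\re s=d^{-k}$.

\begin{proposition}[Plaques Contain Few Orbits]\label{Prop:Plaques}
Suppose that $f$ has $0<|b|<d^{-2}$, and let $\kappa,\delta>0$. For $g$ close to $f$ and $k$ large, every plaque of $g$ of depth $k$ is covered by at most $e^{\kappa k}$ $(k,\delta)$-balls.
\end{proposition}
\begin{proof}
Let $\Pi\subset\C$ be the component that defines the plaque, and let $\tau\in\Pi$. Let $n_1=k+O(1)$ be the first time at which $G\ge G_0$ on the iterated plaque. For $0\le n\le n_1$, let $\rho_n$ be the radius of the largest disk around $\tau$ on which $\Gamma(I(s,\cdot))<d^{n+1}$, and put
\[
\iota_n(u)=g^n(I(s,\tau+\rho_nu)).
\]
On the unit disk, $\Gamma\circ\iota_n$ has supremum $d$, and at $0$ it is less than $d^{-n}$. In particular the maps $\iota_n$ are uniformly bounded on the unit disk. Cauchy's estimate and uniform continuity of $\Gamma$ give $\rho_{n+1}\le C\rho_n$.

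By \eqref{Eq:Gamma}, at time $n_1$ the plaque lies in the part $|w|<|z|/2$ of a vertical disk $\{\varphi=\text{const}\}\subset V^+$. This disk lifts univalently to the $\tau$-plane, so Koebe's theorem gives $\diam\Pi\le C\rho_{n_1}$.

We claim that $\diam\Pi\le e^{\kappa k}\rho_0$ for every $\tau\in\Pi$. Since $D(\tau,c\delta\rho_0)$ is mapped into a $(k,\delta)$-ball, the plaque is then covered by $Ce^{2\kappa k}$ such balls. This suffices because $\kappa$ is arbitrary.

Suppose that the claim fails along a sequence with $g\to f$ and $k\to\infty$. Let $N\le n_1$ be maximal with $\rho_N<\frac13\diam\Pi$, so that $\rho_N\ge e^{\kappa k}\rho_0/C$. By Pliss's lemma, there are at least $ck$ times $n\in[\sqrt k,N-\sqrt k]$ such that
\[
\rho_{n+j}\ge e^{\kappa j/2}\rho_n\qquad(0\le j\le N-n).
\]
For these $n$, the maps $\iota_n$ are uniformly bounded on $|u|<2$, and their limits are non-constant. Let $Y_n$ be the image under $\iota_n$ of a path in the rescaled set $\Pi$ that joins $0$ to the unit circle within the closed unit disk. Then $\diam Y_n\ge c$, and $\Gamma\le d^{-n}$ on $Y_n$. The Schwarz lemma gives $\diam g^j(Y_n)\le Ce^{-\kappa j/2}$ for $j\le N-n$.

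Let $\nu$ be a limit of the measures equidistributed on the points $\iota_n(0)$, $0\le n\le n_1$. It is $f$-invariant. A set of positive $\nu$-measure consists of points $x$ that lie on a continuum $Y\subset K^-$ with
\begin{equation}\label{Eq:Y}
\diam Y\ge c,\qquad \diam f^j(Y)\le Ce^{-\kappa j/2}\quad(j\ge0).
\end{equation}
Attracting cycles of $f$ carry no mass, because they persist and our orbits escape. Hence almost everywhere the larger Lyapunov exponent is non-negative, and the smaller one is at most $\log|b|<-2\log d$.

By Pesin theory, the stable manifold of almost every $x$ has a parametrization $\xi_x\colon\C\to W^s(x)$ with $\xi_x(0)=x$ and $\|\xi_x'(0)\|=1$. It satisfies $f^n(\xi_x(u))=\xi_{f^nx}(\lambda_nu)$, where $d^{2n}\lambda_n\to0$. A set $Y$ as in \eqref{Eq:Y} is a continuum in $W^s(x)$.

The diameter of the component of $0$ in $\{G^-\circ\xi_x=0\}$ is multiplied by $|\lambda_n|$ when we pass from $x$ to $f^nx$. By Poincar\'e recurrence it is almost surely $0$ or $\infty$, so it is $\infty$ for almost every $x$ satisfying \eqref{Eq:Y}. Again by recurrence, for infinitely many $n$ we have $G^-\circ\xi_x\le C_xd^n$ on $|u|\le1/|\lambda_n|$. Beurling's projection estimate now gives, for every fixed $u$,
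\[
G^-(\xi_x(u))\le CC_x\,d^n|\lambda_nu|^{1/2}\longrightarrow0 .
\]
So the entire curve $\xi_x$ lies in the bounded set $K^+\cap K^-$, a contradiction.
\end{proof}

The next lemma says that either $s$ can be changed by a very short move, or it is nearly constant on a set of definite volume.

\begin{lemma}[Short Path or Large Volume]\label{Lem:Volume}
Let $y$ be a point of depth $k\ge1$ within distance $1$ of $X$, and let $0<\theta<1/2$. Fix a branch of $s$ at $y$, and let $\Delta$ be the Euclidean disk around $s(y)$ of radius $\re s(y)/(2dG_0)$. Consider all paths in $B(y,2\theta)$ that start at $y$ and along which $s$ stays in $\Delta$.

Then for every $s'$ in the concentric disk $\frac12\Delta$, either one of these paths ends with $s=s'$, or their endpoints fill a set of volume at least $c\theta^4/k^2$.
\end{lemma}
\begin{proof}
Choose $n$ with $d^nG(y)\in[2G_0,2dG_0)$. Then the exponential is injective on $d^n\Delta$, and $\re s>G_0$ there. We may assume that $\varphi\circ f^n=e^{d^ns}$ near $y$.

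Take a complex line through $y$ with slope $|dw/dz|\le1/2$. It lies in $W$, so on its part where $d^nG>G_0$ the function $\varphi\circ f^n$ is a proper map of degree $d^n$ onto $\{|\zeta|>e^{G_0}\}$. Let $\Omega$ be the component of the preimage of $\exp(d^n\Delta)$ that contains $y$. Then $s\colon\Omega\to\Delta$ is proper of degree at most $d^n$.

The domain $\Omega$ is simply connected. Indeed, $G$ has no flux through a Jordan curve in $\Omega$, so it is harmonic inside. Hence $s$ extends to the inside, with values in $\Delta$ by the maximum principle.

Thus $s$ is conformally a Blaschke product of degree at most $d^n$. Normalize $y$ and $s'$ to be $0$. The product of the moduli of the zeros is then at most $1/2$, so one zero lies within hyperbolic distance $n\log d+C\le Ck$ of $y$ in $\Omega$. If the geodesic to this zero stays in $B(y,\theta)$, we have the first alternative.

Otherwise the geodesic crosses the annulus between the radii $\theta/2$ and $\theta$ before it first leaves $B(y,\theta)$. By Koebe's theorem, one of its points there is the center of a disk in $\Omega$ of radius $\theta/(Ck)$. If this happens on every line, integration over the slopes gives the second alternative.
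\end{proof}

Near $b=0$, a simpler estimate will replace the last two results.

\begin{lemma}[Small Jacobian]\label{Lem:Small}
For $0<\rho\le1$, the $\rho$-neighborhood of $X$ has volume at most $C\rho^{2-\alpha}$, where $\alpha=C/\log(1/|b|)$, and $\alpha=0$ if $b=0$.
\end{lemma}
\begin{proof}
Write this volume as $\rho^2v(\rho)$. On $X$ we have $|z-p(w)|\le R|b|$, so $v(\rho)\le C$ for $c|b|\le\rho\le1$. For $b\ne0$, the map $f^{-1}$ sends $X$ into itself, is $C/|b|$-Lipschitz near $X$, and multiplies volume by $|b|^{-2}$. Hence $v(\rho)\le C^2v(C\rho/|b|)$ for $\rho<c|b|$. Iterate this inequality.
\end{proof}

\section{Horseshoes of Ray Pairs}\label{Sec:Horseshoes}

Let $q$ be a saddle periodic point of $g\in\CC$, and let $\xi\colon\C\to W^u(q)$ be a linearizing parametrization. Each component $T$ of $\{G\circ\xi>0\}$ has a uniformization $\sigma\colon\HH\to T$ with $G(\xi(\sigma(s)))=\re s$. By a \emph{ray in $T$} we mean a curve $s\mapsto\sigma(s+iy)$, $s>0$. It defines the external ray $\psi_n(s)=g^n\xi(\sigma(d^{-n}s+iy))$; for $n<0$ the map $g^n\xi$ is given by the functional equation of $\xi$.

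If $G(\xi(\zeta))=0$, let $r_t(\zeta)$ be the radius of the largest disk around $\zeta$ on which $G\circ\xi<d^{-t}$.

\begin{proposition}[Persistent Horseshoes]\label{Prop:Horseshoe}
Let $f\in\CC$ and $0<h_0<h(f)$. For every $g\in\CC$ close to $f$, the following hold.
\begin{enumerate}
\item[a)] The conclusion of Theorem~\ref{Thm:Horseshoe} is true, and $h(g)\ge h_0$.
\item[b)] There are $\xi$ as above, two distinct components $T_1,T_2$ of $\{G\circ\xi>0\}$, and a constant $C_g$ with the following property. For infinitely many $N$ there is a set $\Sigma\subset D(0,C_g)$ of at least $e^{h_0N}$ points such that:
\begin{itemize}
\item the points $\xi(\zeta)$, $\zeta\in\Sigma$, are $(N,1/C_g)$-separated;
\item each $\zeta\in\Sigma$ is the limit as $s\to0$ of a ray in $T_1$ and of a ray in $T_2$, and both rays lie in $D(\zeta,r_N(\zeta))$ for $s\le d^{-N-C_g}$.
\end{itemize}
\end{enumerate}
\end{proposition}
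\begin{proof}
Take an ergodic measure on $\BB_f$ whose landing points have entropy greater than $h_0$. By Ruelle's inequality one Lyapunov exponent is positive, and so the other is negative. We follow Katok's construction \cite{Ka,KM} and keep track of the rays. It also applies for $b=0$: the stable direction is vertical, and its angle with the unstable one is comparable to $|p'|$ at the preceding point, which is log-integrable.

\emph{Charts.} Fix $\chi>0$ small compared to the exponents and to $\log d$, and then $\kappa\ll\chi$. Choose Lyapunov charts, with bidisks $P(\omega)$ whose sizes and distortion bounds vary at most by a factor $e^\kappa$ under $F$. We take them so small that $G<1/2$ on $P(\omega)$. The local unstable disk $D(\omega)\subset P(\omega)$ is a graph over the first chart coordinate. Its \emph{middle} is the part over the concentric disk that is $100$ times smaller.

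Let $k(\omega)\ge1$ be the least integer such that, for both rays and all $j\ge0$, the arc $\psi_{-j}((0,d^{-k-j}])$ lies in the middle of $D(F^{-j}\omega)$. The definition of landing shows that $k$ is finite on a set of positive measure if $\kappa$ is small. Moreover $k(F^{-1}\omega)\le k(\omega)+1$. So $k$ is finite almost everywhere, and the coboundary $k\circ F^{-1}-k$, being bounded above, is integrable with mean zero. Thus $k(F^n\omega)=o(|n|)$.

Keeping the bidisks fixed, we may therefore enlarge $k$ to a real function with $|k\circ F-k|\le\kappa$ such that $e^{k}$ also bounds the distortion and the inverse size of the charts.

\emph{Shadowing.} Fix a compact set of positive measure on which the charts are continuous and $k\le k_*$. Katok's counting argument gives $\delta_1>0$ with the following property. For arbitrarily large $n$ there are at least $e^{h_0n}$ states with $(n,\delta_1)$-separated landing points, such that all these $\omega$ and $F^n\omega$ lie in one arbitrarily small part of the compact set. We call their orbit segments \emph{loops}.

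We may also assume that $\max|\psi^1_0-\psi^2_0|$ over $[d^{-k_*-2},d^{-k_*}]$ is bounded below on the compact set. Indeed, the event $\psi_0^1=\psi_0^2$ is forward invariant and hence null.

Consider a bi-infinite concatenation of loops. Let $x_i,P_i,D_i,\psi_i$ be the data at time $i$, for one of the two rays, and let $i^*$ be the distance from $i$ to $n\Z$. By the graph transform, every $g$ close to $f$ has a unique orbit $\tilde x_i\in P_i$, with local unstable disks $\tilde D_i\subset P_i$ that do not depend on later loops. The distances from $\tilde x_i$ to $x_i$ and from the graph $\tilde D_i$ to $D_i$ are at most $\rho e^{-\chi i^*}$. Here $\rho$ is as small as we like, if we first choose the ends of the loops close together and then $g$ close to $f$. The orbits $\tilde x$ form a horseshoe of entropy at least $h_0$.

\emph{Rays.} Put
\[
k_i=k_*+\kappa i^*,\qquad J_i=[d^{-k_i-2},d^{-k_i}],\qquad \eps_i=\rho e^{-\chi i^*/2}.
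\]
For $s\in J_i$, let $\gamma_i(s)\in\tilde D_i$ have the same first chart coordinate as $\psi_i(s)$. We use \eqref{Eq:Lip}, the inequality $L^\kappa\le e^{\chi/2}$, and the closeness of $g$ to $f$. They show that $\gamma_i$ lies in the escaping set of $g$, and that a branch of the function $s$ for $g$ stays within distance $C\eps_i$ of the parameter of $\gamma_i$. In the same way, $g(\gamma_i(d^{-k_{i+1}-1}))$ is joined to $\gamma_{i+1}(d^{-k_{i+1}})$ by a short arc in $\tilde D_{i+1}$ along which $s$ moves by at most $C\eps_i$.

Pull all later arcs back to $\tilde D_i$. We obtain a path in $\tilde D_i\cap U^+$ that converges to $\tilde x_i$. It lies in one leaf, by Lemma~\ref{Lem:Slide} or by B\"ottcher's theorem. The variation of $\im s$ along this path is at most
\[
C\sum_{j\ge0}\eps_{i+j}\,d^{-k_{i+j}-j}\le C\eps_i\,d^{-k_i}.
\]
Parametrize the leaf by $\tilde\psi_i$ so that $\im s\to0$ along the path. Then $(\tilde\psi_i)$ is an external ray of $g$, and $\gamma_i(s)=\tilde\psi_i(s')$ for some $s'$ within distance $C\eps_i$ of $s$.

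By Cauchy's estimate, $\tilde\psi_i$ maps the segment $[s',s]$ to an arc of length at most $C\eps_i$, which is tiny compared to $P_i$. By analytic continuation this arc lies in $\tilde D_i$. Hence $\tilde\psi_i(J_i)\subset\tilde D_i$, and $|\tilde\psi_i-\psi_i|\le C\eps_i$ on $J_i$. Pulling back, we find that $\tilde\psi$ lands at $\tilde x$, and that $\tilde\psi_i((0,d^{-k_i}])$ lies in the subdisk of $\tilde D_i$ of relative radius $1/20$.

The two rays obtained in this way are distinct when $\rho$ is small. Now take the uniform Bernoulli measure on sequences of loops and average its image over $n$ iterates. This gives an invariant measure on $\BB_g$ and proves a).

For b), fix one loop, and let $q$ be the saddle given by repeating it. Its two rays are fixed by $F^n$. They lie in different components $T_1,T_2$: two rays in one leaf differ by a translation $s\mapsto s+iy$, and $F^n$ multiplies $y$ by $d^n$.

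For $N\in n\Z$, let $\Sigma$ correspond to the concatenations that use the fixed loop outside $[0,N]$. For $i<0$ they share the disks $\tilde D_i$ and the arcs $\gamma_i$ with $q$. So their points lie in a bounded part of $W^u(q)$, and their rays lie in $T_1$ and $T_2$. Finally, $G<1$ on $\tilde D_N$, so by Koebe's theorem the subdisk of relative radius $1/20$ corresponds to a subset of $D(\zeta,r_N(\zeta))$.
\end{proof}

\section{Continuity of Entropy}\label{Sec:Continuity}

By Proposition~\ref{Prop:Horseshoe}, core entropy is lower semicontinuous. To prove Theorem~\ref{Thm:Main}, it remains to consider a sequence $g_i\to f$ in $\CC$ with $h(g_i)>h_0>0$ and to show that $h(f)\ge h_0$.

\emph{Outline.} Two rays that land together for $g_i$ can degenerate in two ways. They may merge in the limit, or one of them may travel a definite distance at such small potential that its limit lands elsewhere. We count the points of a horseshoe of $g_i$ step by step, and show that neither degeneration leaves more than a negligible number of choices. The remaining steps follow orbits in $\BB_f$.

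Apply Proposition~\ref{Prop:Horseshoe} b) to $g=g_i$ itself. Choose $N=N_i\to\infty$ so large that $C_g\le N$ and that the constants below which depend only on $g$ and $\xi$ are $e^{o(N)}$. We drop the index $i$, and all statements are meant for large $i$. Fix $0<\eta<1/10$. The constants $C$ and $c$ may depend on $\eta$, but those implied by $O(\cdot)$ do not.

\subsection{Cells and Regular Times}
For $\zeta\in\Sigma$ and $0\le t\le N$, write $r_t=r_t(\zeta)$ and
\[
\xi_t(u)=g^t\xi(\zeta+r_tu),\qquad a_t=\log(r_{t-1}/r_t).
\]
The function $G\circ\xi_t$ vanishes at $0$ and has maximum $1$ on the closed unit disk. Cauchy's estimate and uniform continuity of $G$ give $0\le a_t=O(1)$.

The \emph{cell} $Q_t(\zeta)$ is the dyadic square containing $\zeta$ whose side lies in $(r_t/8,r_t/4]$. The number of cells $Q_0$ is bounded independently of $N$. By Cauchy's estimate and separation, so is the number of points of $\Sigma$ in a cell $Q_N$. It is therefore enough to count the cells $Q_N$. The trivial bound is that, for given $Q_{t'}$,
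\begin{equation}\label{Eq:Trivial}
a_{t'+1}+\dots+a_t\le x\quad\text{leaves at most $Ce^{2x}$ choices for $Q_t$.}
\end{equation}

Consider one of the two rays at $\zeta$, in the component with uniformization $\sigma$. Follow it from $\zeta$ until it first reaches $\partial D(\zeta,r_t)$, at the point $\sigma(e_t)$. We call $e_t\in\HH$ the \emph{exit} at time $t$ and write $\re e_t=d^{-\ell_t}$. The sequence $\ell_t$ is non-decreasing, with $t\le\ell_t\le2N$. We call $\ell_t-t$ the \emph{lag}.

A time $t\in[\sqrt N,N]$ is \emph{regular} for $\zeta$ if, for both rays,
\begin{equation}\label{Eq:Regular}
r_{t-j}\ge e^{\eta j}r_t\quad\text{and}\quad\ell_t-\ell_{t-j}\le j/\eta\qquad(1\le j\le t).
\end{equation}

We use Yomdin's theorem on local volume growth \cite{Yo} in the following form. There is $\delta>0$, depending on $\eta$, with this property: for every compact family of holomorphic maps defined near a closed disk, and for all $g$ near $f$, the part of such a disk that lies in a $(j,3\delta)$-ball has image under $g^j$ of area at most $Ce^{\eta j}$. Here area is counted with multiplicity, and the orbits stay within distance $1$ of $X$.

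\begin{lemma}[Geometry at Regular Times]\label{Lem:Regular}\
\begin{enumerate}
\item[a)] The sum of $a_t$ over all irregular times is $O(\eta N)$.
\item[b)] For regular $t$, the maps $\xi_t$ on $|u|<20$ belong to a compact family $\KK$ of non-constant maps that does not depend on $i$.
\item[c)] For regular $t$, the image under $\sigma$ of the unit ball around $e_t$ contains $D(\sigma(e_t),cr_t)$. Among points for which $t$ is regular, a given cell $Q_t$ confines $e_t$ to $C$ unit balls, and a unit ball containing $e_t$ leaves $C$ choices for $Q_t$.
\item[d)] Fix $t'\le t$, a cell $Q_{t'}$, and a $(t-t',2\delta)$-ball. Consider the points $\zeta$ with this cell for which $t'$ and $t$ are regular and $g^{t'}\xi\bigl(\overline{D(\zeta,r_t)}\bigr)$ meets the ball. They have at most $Ce^{2\eta(t-t')}$ different cells $Q_t$.
\end{enumerate}
\end{lemma}
\begin{proof}
a) Going down from $N$, cover the times at which the first inequality in \eqref{Eq:Regular} fails by disjoint intervals $(t-j,t]$ on which $\sum a<\eta j$. They contribute at most $\eta N$. In the same way, the second inequality fails at no more than $2\eta N$ times for each ray.

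b) By \eqref{Eq:Regular} we have $G\circ\xi_t\le d^j$ on $|u|<e^{\eta j}$. Limits are non-constant by the normalization.

c) Between $e_t$ and $e_{t-1}$ the ray has hyperbolic length at most $(\log d)/\eta$, and it covers a distance at least $(e^\eta-1)r_t$. Also, $\sigma$ omits $\zeta$. By Koebe's theorem, $|\sigma'(e_t)|\re e_t$ is comparable to $r_t$. So the image of the unit ball contains a disk of radius $cr_t$ and lies in $D(\zeta,Cr_t)$. Since $\sigma$ is injective, both counting statements follow.

d) For each cell $Q_t$ choose $\zeta$, and a point $\zeta'\in\overline{D(\zeta,r_t)}$ that is mapped into the ball. By b), for small $c$ the disk $D(\zeta',cr_t)$ is mapped by $g^{t'}\xi$ into the corresponding $(t-t',3\delta)$-ball, and its image under $g^t\xi$ has area at least $c$. The cells have at most $C(t-t'+1)$ different sizes, and for each size these disks have bounded overlap. All of them lie in the domain $|u|\le10$ of one map $\xi_{t'}\in\KK$. Now apply Yomdin's theorem.
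\end{proof}

\subsection{Rays with Large Lag}
The following estimate is the main step.

\begin{proposition}[Large Lag Leaves Little Choice]\label{Prop:Lag}
There are $0<\eps_1<\eps_2<1$ and $k_0$, independent of $i$, with the following property. Let $k\ge k_0$ and $t,t_1,t_2$ be integers with
\begin{equation}\label{Eq:Times}
\eta\eps_\nu k\le t-t_\nu\le\eps_\nu k\qquad(\nu=1,2).
\end{equation}
Fix one of $T_1,T_2$. Let $S$ be the set of $\zeta\in\Sigma$ for which $t,t_1,t_2$ are regular and the ray in this component has lag in $[k,k+1)$ at time $t$. Then $S=S_1\cup S_2$, where on $S_\nu$ a given cell $Q_{t_\nu}$ leaves at most $e^{3\eta(t-t_\nu)}$ choices for $Q_t$.
\end{proposition}
\begin{proof}
Put $A=2+(\log d)/\eta$ and $\eps_2=1/(100A)$. By Lemma~\ref{Lem:Regular} c) and \eqref{Eq:Regular}, a given cell $Q_{t_\nu}$ confines $e_t$ to $C$ balls of radius $A(t-t_\nu)\le k/100$. We call the exits in one such ball a \emph{$\nu$-cluster}. Write $\psi_n(s)=g^n\xi(\sigma(d^{-n}s))$.

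\emph{Case 1: $f$ has Jacobian $0$.} Take $\eps_1=\eta\eps_2/2$ and $S_2=S$, and put $\rho=L^{-3k}$. For each exit, consider the image under $\psi_t$ of the unit ball around $d^te_t$. It lies in $X$, and by Lemma~\ref{Lem:Regular} b) and c) its $\rho$-neighborhood has volume at least $c\rho^2$.

Suppose that two such neighborhoods from one $2$-cluster meet. Then the two images are joined by a segment of length at most $2\rho$, along which $s$ moves by less than $1$, by \eqref{Eq:Lip}. By Lemma~\ref{Lem:Monodromy}, the two exits are at distance at most $3$.

Lemma~\ref{Lem:Small} now shows that a $2$-cluster is covered by $C\rho^{-\alpha}$ unit balls, where $\alpha\to0$ as $g\to f$. For $g$ close to $f$ this is at most $Ce^{\eta^2\eps_2k}\le Ce^{\eta(t-t_2)}$, and the claim follows from Lemma~\ref{Lem:Regular} c).

\emph{Case 2: $f$ has non-zero Jacobian.} Put $j=t-t_1$, $\psi=\psi_{t_1}$ and $\theta=e^{-Bj}$. The constant $B$ is large, depending only on $A$, on $L$ and on the H\"older exponent $\beta$ of $\Gamma$. Define $\eps_1$ by $(5B+6A)\eps_1=\eta^2\eps_2$.

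For an exit $e_t$ put $s_1=d^{t_1}e_t$. Let $E(s_1)$ be the set of endpoints of all paths in $U^+$ that start at $\psi(s_1)$, stay within distance $1$ of this point, and along which $s$ stays within distance $2Aj$ of $s_1$. Call the exit \emph{fat} if $E(s_1)$ has volume at least $\theta^5$, and \emph{thin} otherwise. Let $S_2$ and $S_1$ consist of the points with fat and thin exits, respectively.

\emph{Fat exits.} Suppose that $E(s_1)$ and $E(s_1')$ meet for two exits in one $2$-cluster. Then there is a path from $\psi(s_1)$ to $\psi(s_1')$ along which $s$ stays within distance $6Aj$ of $s_1$. The point $\psi(s_1)$ has depth at least $k$, so Lemma~\ref{Lem:Monodromy} shows that $s_1'$ is within distance $6Aj$ of $s_1$.

All the sets $E(s_1)$ lie in a fixed bounded set. Hence the fat exits of a $2$-cluster are covered by $C\theta^{-5}$ balls of radius $6Aj$, and thus by
\[
Ce^{(5B+6A)j}\le Ce^{\eta^2\eps_2k}\le Ce^{\eta(t-t_2)}
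\]
unit balls. The claim for $S_2$ follows from Lemma~\ref{Lem:Regular} c).

\emph{Thin exits.} Consider a $1$-cluster, and let $s_0$ be $d^{t_1}$ times the center of its ball. For a thin exit in this cluster, divide the geodesic from $s_1$ to $s_0$ into $Cj$ short steps. Starting at $\psi(s_1)$, apply Lemma~\ref{Lem:Volume} to each step in turn. All depths lie in $[k/2,2k]$. Since $j\ge\eta\eps_1k$, we have $c\theta^4/k^2\ge\theta^5$ for large $k$, so the second alternative of the lemma would make the exit fat.

We therefore obtain a path of diameter at most $Cj\theta$ from $\psi(s_1)$ to a point $y$ with $s(y)=s_0$. Along it, $s$ stays within distance $Aj+1$ of $s_0$. The path starts in $K^-$, so $\Gamma\le C(j\theta)^\beta$ on it. By the choice of $B$,
\[
C(j\theta)^\beta e^{Aj+1}<1\qquad\text{and}\qquad Cj\theta L^j<\delta .
\]
By the first inequality and Lemma~\ref{Lem:Slide}, the point $y$ lies in the plaque through $\psi(s_0)$. By the second, the orbits of $y$ and $\psi(s_1)$ stay $\delta$-close for $j$ iterations.

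This plaque is the same for the whole cluster. Apply Proposition~\ref{Prop:Plaques} with $\kappa=\eta^2\eps_1/4$. It shows that the points $\psi(s_1)=g^{t_1}\xi(\sigma(e_t))$ lie in at most $e^{\eta j/2}$ $(j,2\delta)$-balls. By Lemma~\ref{Lem:Regular} d), there are at most $Ce^{5\eta j/2}\le e^{3\eta j}$ choices for $Q_t$.
\end{proof}

\subsection{Passing to the Limit}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
Each $\zeta\in\Sigma$ defines a state $\omega(\zeta)$, consisting of $g$, the two rays, and the orbit of $\xi(\zeta)$. After passing to a subsequence, the measures equidistributed on the states $F^t\omega(\zeta)$, for $\zeta\in\Sigma$ and $1\le t\le N$, converge to an $F$-invariant measure $m$ on the states of $f$.

\emph{Typical orbit segments.} Almost every ergodic component of $m|_{\BB_f}$ has landing entropy at most $h(f)$. Apply the Shannon--McMillan--Breiman theorem to a partition of diameter less than $\delta$. For every large $M$ we get at most $e^{M(h(f)+\eta)}$ sequences $(y_{-M},\dots,y_0)$ with the following property. If $\mathcal O$ is the open set of states whose orbit satisfies $|x_n-y_n|<\delta$ on $[-M,0]$ for one of these sequences, then $m(\BB_f\sm\mathcal O)<\eta$.

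\emph{Constants.} We make the following choices, in this order.
\begin{itemize}
\item Take $M$ as above, large compared to all previous constants.
\item Take $\delta_0>0$ such that, for each map in $\KK$, the set in $|u|\le2$ where its derivative has norm less than $2\delta_0$ is covered by $C$ disks of radius $e^{-M\sup a_t}$. This is possible, with $C$ independent of $M$, because $\KK$ is a compact family of non-constant maps.
\item Take $c_0\in(0,1)$ such that the maps in $\KK$ whose derivative at $0$ has norm at least $\delta_0$ are uniformly bi-Lipschitz on $|u|\le c_0$.
\item Take an integer $M'\ge(1+\log(1/c_0))/\eta$.
\item Enlarge the integer $k_0$ so that $\eta\eps_1k_0\ge M$, and put $k_1=M+k_0+M'/\eta$.
\end{itemize}
Call a regular time \emph{deep} if one of the two lags is at least $k_0$, and \emph{shallow} otherwise. At a deep time we fix such a ray and let $k$ be the integer part of its lag.

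\emph{States that survive in the limit.} For constants $C_1,c_1>0$ that are independent of $i$ and specified below, let $\GG$ be the compact set of states of $f$ such that
\begin{gather}
\psi^\nu_{-j}\bigl((0,d^{-k_1-j}]\bigr)\subset\overline{B(x_{-j},C_1e^{-\eta j})}\qquad(j\ge0,\ \nu=1,2),\label{Eq:G1}\\
|\psi^1_0(d^{-k_1})-\psi^2_0(d^{-k_1})|\ge c_1.\label{Eq:G2}
\end{gather}
If a state in $\GG$ returns to $\GG$ at arbitrarily large times, then \eqref{Eq:G1} at these times shows that both rays land at $x$. They are distinct by \eqref{Eq:G2}. By Poincar\'e recurrence, $m(\GG\sm\BB_f)=0$.

Hence $\GG\cup F\GG\cup\dots\cup F^M\GG$ has a closed neighborhood $\mathcal N$ with $m(\mathcal N\sm\mathcal O)<\eta$. The set $\mathcal N\sm\mathcal O$ is closed. So after discarding at most half of $\Sigma$, we may assume that each $\omega(\zeta)$ visits it at no more than $2\eta N$ times $t\le N$.

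\emph{Usable times.} Call a regular time $t$ \emph{usable} if
\begin{enumerate}
\item[(i)] when $t$ is deep, there are regular times $t_1,t_2$ that satisfy \eqref{Eq:Times};
\item[(ii)] there is a regular time $t^+\in(t,t+M']$ with $r_{t^+}\le c_0r_t$;
\item[(iii)] $F^t\omega(\zeta)\notin\mathcal N\sm\mathcal O$.
\end{enumerate}
We claim that
\begin{equation}\label{Eq:Unusable}
\sum_{t\text{ not usable}}a_t=O(\eta N).
\end{equation}
Irregular times and condition (iii) have already been dealt with.

For (i), regard all times in $[-2N,0]$ as irregular. If (i) fails, then for $\nu=1$ or $2$ there is a maximal run of irregular times of length at least $\eps_\nu k/2$ that ends at most $\eta\eps_\nu k+1$ steps before $t$. So a run of length $n$ is responsible for at most $3\eta n$ such times $t$, and their total number is $O(\eta N)$.

For (ii), divide $[1,N]$ into intervals of length $M'$, and let $t^*$ be the last regular time in one of them. Every regular time $t$ in this interval at which (ii) fails has $r_{t^*}>c_0r_t$. So these times contribute at most $\log(1/c_0)+O(1)$ per interval. This proves \eqref{Eq:Unusable}.

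\emph{Shallow steps.} Let $t$ be usable and shallow, and let $t'$ be the first regular time in $[t-M,t]$. We claim that $Q_{t'}$ leaves at most $Ce^{M(h(f)+3\eta)}$ choices for $Q_t$.

Suppose first that $\|\xi'_{t'}(0)\|<\delta_0$. The maps $\xi_{t'}$ for points with the same cell differ by affine changes of variable with ratio at most $2$. By the choice of $\delta_0$, the point $\zeta$ lies in one of $C$ disks whose radius is at most a constant times the smallest possible $r_t$. This leaves at most $CM$ cells $Q_t$.

Now suppose that $\|\xi'_{t'}(0)\|\ge\delta_0$. Regularity of $t^+$ gives $\ell_{t^+}\le\ell_t+M'/\eta\le t'+k_1$. So for $s\le d^{-t'-k_1}$ both rays lie in the closed disk of radius $c_0r_{t'}$ around $\zeta$. By \eqref{Eq:Regular} at $t'$ and the Schwarz lemma, the state $F^{t'}\omega(\zeta)$ satisfies \eqref{Eq:G1} for all $j\le\sqrt N$, with a uniform $C_1$.

The two points of the rays with $s=d^{-t'-k_1}$ lie in different components $T_1$ and $T_2$, so $G\circ\xi$ vanishes somewhere on the segment between them. By equicontinuity of $G\circ\xi_{t'}$, their distance is at least a definite multiple of $r_{t'}$. Since $\xi_{t'}$ is bi-Lipschitz on $|u|\le c_0$, we obtain \eqref{Eq:G2} with a uniform $c_1$.

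By compactness, $F^{t'}\omega(\zeta)$ is as close to $\GG$ as we like once $i$ is large. Thus $F^t\omega(\zeta)\in\mathcal N$, and by (iii) this state lies in $\mathcal O$. So the orbit between the times $t'$ and $t$ lies in one of $e^{M(h(f)+\eta)}$ $(t-t',2\delta)$-balls. Lemma~\ref{Lem:Regular} d) proves the claim.

\emph{The count.} For each $\zeta$ we descend from time $N$ to time $0$. First go to the last usable time. From a usable time $t$, make a \emph{main step} to a time $t'$ as follows. If $t$ is shallow, $t'$ is as above. If $t$ is deep, choose $t_1,t_2$ as in (i), and take $t'=t_\nu$ where $\zeta\in S_\nu$. Then make a \emph{passive step} from $t'$ to the last usable time that is at most $\min(t',t-M)$, or to $0$ if there is none, and repeat. The initial step also counts as passive.

There are at most $N/M+1$ steps of each kind. Apart from its upper end, a passive step passes only over times that are not usable. By \eqref{Eq:Trivial} and \eqref{Eq:Unusable}, the passive steps together leave $e^{O(\eta N)}$ choices, since $M$ is large.

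Each deep step leaves at most $e^{3\eta(t-t')}$ choices, by Proposition~\ref{Prop:Lag}. Each shallow step leaves at most $Ce^{M(h(f)+3\eta)}$ choices. The corresponding intervals $[t',t]$ and $[t-M,t]$ do not overlap.

These bounds are for fixed combinatorial data: the types and lengths of the steps, the integer bounds $x$ in \eqref{Eq:Trivial}, and for deep steps the ray and the numbers $\nu$, $k$, $t-t_1$, $t-t_2$. The data consist of $O(N/M)$ non-negative integers with sum at most $CN$. So there are at most $e^{CN(\log M)/M}\le e^{\eta N}$ possibilities for them.

Altogether,
\[
\tfrac12e^{h_0N}\le e^{N(h(f)+O(\eta))}.
\]
Letting $i\to\infty$ and then $\eta\to0$ gives $h_0\le h(f)$.
\end{proof}

\end{document}
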